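\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\def\lan{\langle}
\def\ran{\rangle}
\def\Diff{{\rm Diff}}
\def\Ad{{\rm Ad}\,}
\def\Exp{{\rm Exp}}
\def\id{{\rm id}}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}
\def\IR{{\rm IR}}
\def\UV{{\rm UV}}
\def\a{\alpha}
\def\de{\delta}
\def\e{\varepsilon}
\def\ga{\gamma}
\def\la{\lambda}
\def\phi{\varphi}
\def\th{\theta}
\def\om{\omega}
\def\Om{\Omega}
\def\A{{\cal A}}
\def\B{{\cal B}}
\def\D{{\cal D}}
\def\G{{\cal G}}
\def\H{{\cal H}}
\def\K{{\cal K}}
\def\M{{\cal M}}
\def\N{{\cal N}}
\def\MM{{\mathfrak M}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{{\bf The $c$-Theorem for Local Nets.\\
Conformal Symmetry at Long and Short Distances}}
\author{Claude}
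\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
To every Haag dual net of von Neumann algebras on two-dimensional
Minkowski space we attach two non-increasing functions $c_\pm(r)$,
defined by the vacuum correlations between wedges at distance $r$.
Neither a stress-energy tensor nor scale invariance is assumed.
If these functions are finite somewhere, the massless excitations form
diffeomorphism covariant nets on the circle with central charges
$c_\pm(\infty)$. If they are bounded, the observables on the light rays
form diffeomorphism covariant nets with central charges $c_\pm(0)$,
whose stress-energy tensors generate the translations. If the values
at the two ends agree, the net itself is conformal.

For split nets with finite 2-interval index, the massless excitations are
conformal with no assumption on $c_\pm$, and covariance under a single
dilation implies conformal covariance. As an application, the
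$A$-$D$-$E$ classification of Kawahigashi and Longo describes the massless
excitations of any net with $c_\pm(r)<1$ at one distance.
\end{abstract}

\section{Introduction}

Kawahigashi and Longo \cite{KL} classified the diffeomorphism covariant
local nets on $S^1$ with central charge $c<1$. Diffeomorphism covariance
is an axiom in their work, and the central charge is defined through it.
The physical interest of such a list comes from a belief about theories
that have no such symmetry. A general two-dimensional quantum field theory
should become conformal at long and at short distances, the central
charge should decrease from the short distance end to the long distance
end, and a scale invariant theory should already be conformal.

The standard support for this belief is the $c$-theorem of Zamolodchikov
\cite{Z}, with its complement by Polchinski \cite{P}. These arguments,
like the more recent one in \cite{HM}, start from a stress-energy tensor
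and study its correlation functions. The argument of Casini and Huerta
\cite{CH} uses regularized entanglement entropies and takes the conformal
theories at the two ends as given.

In algebraic quantum field theory one is given only the local algebras,
the translations and the vacuum. To find a stress-energy tensor from these
data is the strong form of the quantum Noether problem \cite{BDL}, and it
is not always possible. There are M\"obius covariant nets without
diffeomorphism covariance \cite{GLW,Ko,CW}, and dilation covariant nets
without M\"obius covariance \cite{MT}. On the positive side, M\"obius
covariance follows from dilation covariance and modular assumptions, on
the line by \cite{GLW} and in two dimensions by \cite{MT}. These results
give no Virasoro algebra and no central charge.

In this paper we prove a $c$-theorem for local nets in which the conformal
nets at both ends are constructed. Take two opposite wedges at distance $r$
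and move one of them by a small light-like translation. We let $c_+(r)$ and
$c_-(r)$, one for each light-like direction, measure how well the vacuum
reveals this displacement to observables in the two wedges. Up to a
constant, they are quantum Fisher informations in the sense of \cite{He}.
They take values in $[0,\infty]$, and they are non-increasing by isotony
and Lorentz covariance. Our main result, Theorem \ref{main}, says the
following.
\begin{enumerate}
\item If $c_\pm(r)$ is finite for one $r$, the massless excitations moving
in the corresponding direction form a diffeomorphism covariant net on
$S^1$, with central charge exactly $c_\pm(\infty)$.
\item If $c_\pm(0)$ is finite, the observables on the corresponding light
ray form a diffeomorphism covariant net on $S^1$, with central charge
exactly $c_\pm(0)$. Its stress-energy tensor is a density for the momentum
of the original net.
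\item If both functions are finite and constant, the original net is
conformal.
\end{enumerate}
So the limiting values obey the restrictions of \cite{FQS}, and below $1$
the limiting nets are in the list of \cite{KL}.

For the diffeomorphism covariance in 1, the finiteness assumption can be
replaced by a purely algebraic one: the split property, together with an
operator valued weight for one 2-interval inclusion. This covers finite
2-interval index \cite{KLM}, and agrees with the proposal in \cite{BCM}
that violations of duality are the obstruction to Noether currents. Under
the same assumption, covariance under one dilation forces conformal
covariance (Theorem \ref{scale}). In physical terms, every fixed point of
the renormalization group is then conformal, and there are no cycles.

The proof goes as follows. In Section \ref{prelim} we define $c_\pm$ and
the two limiting M\"obius covariant nets. Section \ref{chiral} treats a net
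on $S^1$ with a {\sl shift}, a family of isomorphisms that fix one
half-line and translate the opposite one. Connes cocycles then implement
all piecewise M\"obius maps. The central step is to write one and the same
vector as a cocycle for different intervals. The three resulting analytic
continuations fit together around a point, and the removable singularity
theorem gives a Lipschitz estimate, which amounts to the finiteness of the
central charge. This estimate lets us pass to all diffeomorphisms. In
Section \ref{exist} we produce shifts for two-dimensional nets, in Section
\ref{cthm} we prove the main theorem, and Section \ref{appl} contains the
applications.

Several ingredients come from earlier work. Carpi and Weiner \cite{CW,W}
used piecewise M\"obius maps to prove uniqueness of a given diffeomorphism
symmetry. A modular origin of this symmetry was proposed in \cite{SW}, and
for lattice systems in \cite{KLLMS}. Geometric modular groups for disjoint
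intervals appear in \cite{KL2}. The massless excitations are Buchholz's
waves \cite{Bu}. Nets on light rays are related to scaling limits in
\cite{BLM}, and the use of light-like deformations is as in \cite{CH,CTT}.
For modular theory we refer to \cite{T}.

\section{Preliminaries}
\label{prelim}

Hilbert spaces are separable, and inner products are linear in the second
variable. We write $\om=\lan\Om,\cdot\,\Om\ran$ for the vacuum state. For a
von Neumann algebra $M$, let $H(M)$ be the closure of the real space
$M_{\rm sa}\Om$. If $\Om$ is cyclic and separating for $M$, then
$H(M')=\{\eta:\im\lan\eta,H(M)\ran=0\}$.

\subsection{Nets on $S^1$}
\label{circle}

We identify $S^1$ with $\R\cup\{\infty\}$ and write $I'$ for the interior
of the complement of an interval $I$. M\"obius covariant nets are local and
irreducible, and {\it conformal} means diffeomorphism covariant, both as in
\cite[Section 2.1]{KL}. The trivial net counts as conformal with $c=0$.
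A M\"obius covariant net $\B$ is a net of factors with the Reeh-Schlieder
property and Haag duality on $S^1$, and the modular group of
$\B(0,\infty)$ is given by $x\mapsto e^{-2\pi t}x$, see \cite{GL}. It is
{\it additive}: $\B(I)$ is generated by the algebras of any open cover of
$I$ by subintervals \cite{FJ}. We put $\a_g=\Ad U(g)$.

We shall use \cite[Theorem 1.4]{GLW}. It concerns a local net on $\R$,
covariant under translations and dilations, with an invariant vector that
is cyclic and separating for each interval. Such a net extends to a
M\"obius covariant net on $S^1$ if the modular group of a half-line is given
by the dilations as above.

A conformal net has a stress-energy tensor $T$, with $e^{iT(f)}=U(\Exp f)$
up to a phase for smooth real vector fields $f$. By \cite[Section 4]{CW},
$T(f)$ is essentially self-adjoint on every core of $L_0$ as soon as
$\sum|\hat f_n|(1+|n|^{3/2})<\infty$, and $e^{iT(f)}$ is strongly continuous
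in $f$ for this norm. Each space $\B(I)\Om$ contains a core of $L_0$, by the
Reeh-Schlieder argument in the graph norm.

\subsection{Nets on two-dimensional Minkowski space}

We use the coordinates $x=x^1+x^0$, $y=x^1-x^0$, and write $p<q$ if both
coordinates of $p$ are smaller than those of $q$. The wedges are
$R(p)=\{q:q>p\}$ and $L(p)=\{q:q<p\}$. A double cone is a set
$O=R(p)\cap L(q)=I\times J$ with $p<q$. We call $p,q$ its corners and
$r=(|I||J|)^{1/2}$ its size.

A {\it two-dimensional net} is a map $O\mapsto\A(O)\subset B(\H)$ from
double cones to von Neumann algebras with the following properties. The
algebras of other open regions are generated by the double cones inside.
\begin{itemize}
\item[{\bf A.}] {\it Isotony and locality}. The map is increasing, and
space-like separated algebras commute.
\item[{\bf B.}] {\it Covariance}. The translations are implemented by
$U(x,y)=e^{i(xP_+-yP_-)}$, with strongly commuting $P_\pm\ge0$.
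\item[{\bf C.}] {\it Vacuum}. The translation invariant vectors are the
multiples of a unit vector $\Om$, which is cyclic for every $\A(O)$.
\item[{\bf D.}] {\it Duality}. $\A(R(p))'=\A(L(p))$ and
$\A(O)=\A(R(p))\cap\A(L(q))$.
\end{itemize}
Given the first equality in {\bf D}, the second is obtained by passing to
the dual net. By Borchers' theorem \cite{B3}, the modular group of
$\A(R(0))$ acts on the translations, and hence on the net, as the boosts
$(x,y)\mapsto(e^{-2\pi t}x,e^{2\pi t}y)$. A boost invariant vector is
translation invariant by Mautner's lemma, so it is a multiple of $\Om$. In
particular the wedge algebras are factors.

We put $\tau_\de=\Ad U(\de,0)$. All objects with the index $+$ refer to the
$x$-direction. Those with the index $-$ are the same objects for the mirror
image of $\A$ under $x^1\mapsto-x^1$, so they need no separate treatment.

\subsection{The functions $c_\pm$}

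Let $O=I\times J$ have corners $p,q$. Here we allow the degenerate case
where $J$ is a point. Put
\[
\M(O)=\A(L(p))\vee\A(R(q)).
\]
Let $\MM(O)$ be the dense $*$-subalgebra spanned by the products $XY$ with
$X\in\A(L(p))$, $Y\in\A(R(q))$ and $\de\mapsto\tau_\de(Y)$ smooth in norm.
It is an algebraic tensor product, since wedge algebras are factors. For
$I=(a,b)$ and $\de>-|I|$, put $I_\de=(a,b+\de)$ and $O_\de=I_\de\times J$.
We then have an isomorphism
\[
\pi_\de:\MM(O)\to\MM(O_\de),\qquad \pi_\de(XY)=X\tau_\de(Y).
\]
Let $\Phi(Z)=\frac{d}{d\de}\om(\pi_\de Z)|_{\de=0}$, so that
$\Phi(XY)=i\lan X^*\Om,P_+Y\Om\ran$. We define
\begin{equation}\label{defc}
F(O)=\sup_{Z=Z^*\in\MM(O),\ \|Z\Om\|\le1}\Phi(Z)^2,\qquad
c_+(r)=\frac{3\pi^2}{2}\,|I|^2F(O).
\end{equation}

\begin{lemma}\label{mono}
The number $c_+(r)\in[0,\infty]$ depends only on the size $r$ of $O$. It is
non-increasing in $r$, and $c_+(0)=\lim_{r\to0}c_+(r)$.
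\end{lemma}

\begin{proof}
A boost that multiplies $|I|$ by $\la$ divides $F$ by $\la^2$. Enlarging $J$
with $I$ fixed makes $\MM(O)$ smaller. Finally, $\Phi(Z)$ and $Z\Om$ vary
continuously when the factors $Y$ in $Z$ are translated in the
$y$-direction.
\end{proof}

We write $c_+(\infty)=\lim_{r\to\infty}c_+(r)$.

\subsection{The infrared and the ultraviolet nets}

Let $e$ be the projection onto $\H_+=\ker P_-$. The group $U(0,y)$
normalizes the algebra $\A(I\times\R)$ of a light-like strip and fixes its
cyclic vector $\Om$. So it lies in this algebra, by positivity of the energy
\cite{B1}, and so does $e$. For bounded $I=(a,b)$ we put
\[
\B^{\IR}_+(I)=e\A(I\times\R)e,\qquad
\N(I)=\A(R(a,0))\cap\A(L(b,0)).
\]
The $x$-translations and the boosts act on both families as the
translation-dilation group of $\R$.

\begin{lemma}\label{limits}
$\B^\IR_+$ extends to a M\"obius covariant net on $\H_+$. Restriction to
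$\H_+$ gives isomorphisms
\[
\bigcap_y\A(R(a,y))\cong\B^\IR_+(a,\infty),\qquad
\bigcap_J\M(I\times J)\cong\B^\IR_+(I'),
\]
and likewise for left half-lines.

The space $\K=\overline{\N(I)\Om}$ is independent of $I$, and the
restriction of $\N$ to $\K$ extends to a M\"obius covariant net $\B_+^\UV$.
\end{lemma}

\begin{proof}
Put $R_a=\bigcap_y\A(R(a,y))$ and $L_a=\bigcap_y\A(L(a,y))$. Each commutes
with a strip algebra, hence with $e$. For $Z\in\A(R(a,y))$, a weak limit
point $Z^+$ of the averages $s^{-1}\int_0^s\Ad U(0,t)(Z)\,dt$, $s\to\infty$,
lies in $R_a$ and satisfies $Z^+e=eZe$. It follows that the algebras
$\B^\IR_+(a,b)$, $b>a$, generate $R_ae$. In the same way left half-lines give
$L_ae$, and locality follows. The boosts are the modular group of $R_0$,
because they preserve this subalgebra of $\A(R(0))$. So
\cite[Theorem 1.4]{GLW} applies. By Haag duality
$\B_+^\IR(I')=\A(I\times\R)'e$. The restriction maps are injective because
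$\Om$ is separating.

Let $\eta\perp\N(0,1)\Om$ and $Z\in\N(0,b)$. If $\Delta$ is the modular
operator of $\A(R(0))$, then $\lan\eta,\Delta^{it}Z\Om\ran$ vanishes for
large $t$, hence for all $t$ by analyticity. Thus $\overline{\N(a,b)\Om}$ is
independent of $b$, and similarly of $a$. The boosts are the modular group of
$\N(0,\infty)=\bigvee_b\N(0,b)$, and the same theorem applies.
\end{proof}

In both cases the algebra of the half-line $(a,\infty)$ is identified with a
subalgebra of $\A(R(a,0))$. If $Q$ is a unitary in the former, or a
self-adjoint operator affiliated with it, we write $\tilde Q$ for the
corresponding operator on $\H$.

\section{Shifts and diffeomorphism covariance}
\label{chiral}

In this section $\B$ is any M\"obius covariant net on $S^1$. A {\it shift}
of $\B$ is a family of isomorphisms $\th_\de:\B(I')\to\B((I_\de)')$, given for
all bounded $I=(a,b)$ and all $\de>-|I|$, such that:
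\begin{itemize}
\item[(S1)] $\th_\de$ is the identity on $\B(-\infty,a)$ and the translation
by $\de$ on $\B(b,\infty)$;
\item[(S2)] the maps for different $I$ are compatible with restriction;
\item[(S3)] $\th_\de\th_{\de'}=\th_{\de+\de'}$, and
$\a_g\th_\de\a_g^{-1}=\th_{\la\de}$ for $g(x)=\la x+\mu$, $\la>0$.
\end{itemize}
A {\it profile} in $I$ is a smooth real function $f$ on $\R$ with
$f(-\infty)=0$ and $f'$ compactly supported in $I$. Its {\it height} is
$f(+\infty)$. We regard $f$ as the $C^1$ vector field $f(x)\partial_x$ on
$S^1$.

\begin{theorem}\label{shift}
A M\"obius covariant net with a shift is conformal. If $f$ is a profile of
height $1$ in $I$, then $\Ad e^{i\de T(f)}=\th_\de$ on $\B(I')$ for $\de\ge0$.
Let $\eta_I$ be the vector of least norm in the closure of the set of the
vectors $T(f)\Om$ for these $f$. Then
\begin{equation}\label{eta}
i\eta_I\in H(\B(I')),\qquad \|\eta_I\|^2=\frac{c}{6\pi^2|I|^2},
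\end{equation}
where $c$ is the central charge.
\end{theorem}

The proof occupies the following four subsections.

\subsection{Piecewise M\"obius maps}

Let $\G$ be the group of orientation preserving $C^1$ diffeomorphisms of
$S^1$ that are locally M\"obius outside finitely many {\it break points}.
The {\it kink} of $\ga\in\G$ at $p$ is $-1/2$ times the jump of $\ga''/\ga'$
at $p$, computed in M\"obius coordinates. It is a cotangent vector at $p$,
vanishing exactly when $p$ is not a break point. The kink of $\ga_1\ga_2$
at $p$ is the kink of $\ga_2$ plus the pull-back of the kink of $\ga_1$.

Let $k_\de$ be the germ at $\infty$ equal to $x$ near $-\infty$ and to $x+\de$
near $+\infty$. The germ of $\ga$ at any point $p$ has the form $gk_\de h^{-1}$
with $g,h$ M\"obius. We assign to it the germ of isomorphisms
$\th_{\ga,p}=\a_g\th_\de\a_h^{-1}$. By (S2) and (S3) this is well defined and
respects composition, and by (S1) it restricts to $\th_{\ga,q}$ for $q$ near
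$p$. So, by additivity, we have compatible isomorphisms
$\th_\ga:\B(K)\to\B(\ga K)$ for all sufficiently short arcs $K$.

A unitary $u$ {\it implements} $\ga$ at $p$ if $\Ad u=\th_\ga$ on $\B(K)$ for
some arc $K\ni p$. If this holds for all $p$, then $u$ is unique up to a
phase, by additivity. The elements of $\G$ that have such an implementer form
a subgroup $\G_0$ containing the M\"obius group. The next two lemmas adapt
ideas from \cite{DFK} and \cite{GL}, respectively.

\begin{lemma}\label{conj}
If $\ga\in\G$ and $g$ is M\"obius, then $\ga g\ga^{-1}\in\G_0$.
\end{lemma}

\begin{proof}
The parabolic one-parameter subgroups generate the M\"obius group, so we may
assume that $g$ is the translation by an arbitrarily small $\de>0$. Choose
$\e>0$ such that $\th_\ga$ is defined on all arcs of length $4\e$. Choose
bounded intervals $I_1<\dots<I_m$, of arc length less than $\e/2$, such that
any two neighbours in the list $\infty,I_1,\dots,I_m,\infty$ lie in an arc
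shorter than $\e$. Isomorphisms between algebras in standard form are
spatial, so some unitary $W_j$ induces $\th_\de$ on $\B(I_j')$. Put $W_0=U(g)$,
$W_{m+1}=1$ and $u_j=W_jW_{j+1}^*$.

For small $\de$, Haag duality gives $u_j\in\B(K_j)$ with $K_j$ shorter than
$\e$. It also shows that $\Ad W_j$ maps $\B(K)$ into $\B(K^+)$, where $K$ is
any arc shorter than $\e$ and $K^+$ is its $\e$-neighbourhood. We claim that
\[
\Ad\big(\th_\ga(u_j)\cdots\th_\ga(u_m)\big)\th_\ga(Z)=\th_\ga(W_jZW_j^*),
\qquad Z\in\B(K).
\]
This follows by descending induction on $j$. If $K_j$ misses $K^+$, neither
side changes at the $j$-th step, by locality. Otherwise $\th_\ga$ is a
homomorphism on $\B(K_j\cup K^+)$. The case $j=0$ is the assertion.
\end{proof}

\begin{lemma}\label{ends}
If a unitary $w$ implements $\ga\in\G$ at all points of $I\cup I'$, then it
does so at the end points of $I$ too.
\end{lemma}

\begin{proof}
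Let $g_s$ be the dilations of $I$, and let $V_s$ implement $\ga g_s\ga^{-1}$.
Then $w^*V_sw$ and $U(g_s)$ act in the same way on $\B(I)\vee\B(I')$, so they
agree up to a phase. Let $K$ be a short arc around an end point, and put
$\pi=\Ad w^*\circ\th_\ga$ on $\B(K)$. Then $\pi\a_{g_s}=\a_{g_s}\pi$ whenever
$g_sK\subset K$. As $g_sK$ shrinks to the end point, $\a_{g_s}(Z)\to\om(Z)1$
weakly. Since $\pi$ is normal, we get $\om\circ\pi=\om$. As $\pi$ is the
identity on $\B(K\cap I)$, we have $\om(X\pi(Z)Y)=\om(XZY)$ for $X,Y$ in this
algebra. Hence $\pi(Z)=Z$.
\end{proof}

For $\rho>-1$, define a diffeomorphism $K_\rho$ of $(0,\infty)$ by
\[
K_\rho(x)=(1+\rho)x-\rho\quad(x\ge1),\qquad K_\rho(1/x)=1/K_\rho(x).
\]
Its only kink is $\rho$, at the point $1$. Composing a shift with M\"obius
maps, we obtain an automorphism $\beta_\rho$ of $\B(0,\infty)$ with the germs
of $K_\rho$. This is a one-parameter group in $\log(1+\rho)$. By (S3) it is
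pointwise weakly continuous for $\rho\ne0$. So it is measurable, and
therefore acts strongly continuously on the separable predual.

Put $\psi_\rho=\om\circ\beta_\rho$ and $s=e^{-2\pi t}$. The Connes cocycle
$[D\psi_\rho:D\om]_t$ acts on $\B(0,\infty)$ as
$\beta_\rho^{-1}\sigma^\om_t\beta_\rho\sigma^\om_{-t}$, and trivially on
$\B(-\infty,0)$. By Lemma \ref{ends} it implements $\phi_{\rho,s}^{-1}$, where
\begin{equation}\label{phi}
\phi_{\rho,s}(x)=sK_\rho^{-1}(K_\rho(x)/s)\quad(x>0),\qquad
\phi_{\rho,s}(x)=x\quad(x\le0).
\end{equation}
For $\rho\ne0$ and $s\ne1$, the break points of $\phi_{\rho,s}$ are
$0,1,\infty$ and $K_\rho^{-1}(s)$, and the kink at $1$ is $\rho$.

\begin{proposition}\label{G0}
$\G_0=\G$.
\end{proposition}

\begin{proof}
Suppose that $\ga$ has at most three break points. We may assume that they lie
in $\{0,1,\infty\}$ and that $\ga$ fixes these points. On each of the three arcs
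the derivatives at the two ends are reciprocal. So all three derivatives are
$1$, and $\ga=\id$.

Suppose that $\ga$ has at least four break points. Passing to the inverse if
necessary and conjugating, we may assume that $0,1,q,\infty$ are among them,
with $q>1$, and that the kink $\rho$ at $1$ is positive. For $s=K_\rho(q)$,
the map $\ga\phi_{\rho,s}^{-1}$ has fewer break points. We conclude by
induction.
\end{proof}

We thus have a projective representation $U$ of $\G$. By additivity,
$\Ad U(\ga)$ maps $\B(I)$ onto $\B(\ga I)$, and its restriction to $\B(I)$
depends only on $\ga|_I$.

\subsection{The Lipschitz estimate}

We need a form of the flat tube theorem of Malgrange and Zerner.

\begin{lemma}\label{tube}
Let $S=\{\zeta\in\C^2:\im\zeta_1,\im\zeta_2\ge0,\ \im(\zeta_1+\zeta_2)\le b\}$,
and let $S_0\subset S$ be the set where at least one variable is real. Let $G$
be a bounded continuous Hilbert space valued function on $S_0$, holomorphic in
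each variable when the other one is real. Then $G$ extends continuously to $S$
and holomorphically to its interior, with the same bound.
\end{lemma}

\begin{proof}
The complex lines $\zeta_1+\zeta_2={\rm const}$ meet $S$ in strips with
boundary in $S_0$. Hence extensions are unique, and an entire function bounded
on $S$ has the same supremum on $S$ as on $S_0$. The function
$G_\e=e^{-\e(\zeta_1^2+\zeta_2^2)}G$ is uniformly continuous. Convolve
$G_\e|_{\R^2}$ with a Gaussian approximate identity. The resulting entire
functions converge uniformly to $G_\e$ on $S_0$, by a shift of contour, hence
they converge uniformly on $S$. This extends $G_\e$, and so $G$. The bound
follows as $\e\to0$.
\end{proof}

Let $\Delta_\rho$ be the relative modular operator of $\psi_\rho$ and $\om$.
Thus $\Delta_\rho^{it}\Om=[D\psi_\rho:D\om]_t\Om$, and
$\xi_\rho=\Delta_\rho^{1/2}\Om$ represents $\psi_\rho$ in the natural cone.

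\begin{proposition}\label{lip}
$\|\xi_\rho-\Om\|=O(|\rho|)$ as $\rho\to0$. Consequently $\rho\mapsto\psi_\rho$
is differentiable in norm at $0$.
\end{proposition}

\begin{proof}
{\it Step 1.} Since $\psi_\rho$ is norm continuous, $\xi_\rho$ is continuous
and $\log\Delta_\rho$ is continuous in the strong resolvent sense. So
$\Delta_\rho^w\Om=\Delta_\rho^w(1+\Delta_\rho^{1/2})^{-1}(\Om+\xi_\rho)$ is
jointly continuous for $0\le\re w\le1/2$. For $\im s\ge0$, $s\ne0$, put
\[
\Psi(\rho,s)=\frac{\Delta_\rho^w\Om}{\lan\Om,\Delta_\rho^w\Om\ran},\qquad
w=\frac{\log s}{2\pi i}.
\]
For $s$ in a compact set, this is defined for small $\rho$ and tends uniformly
to $\Om$ as $\rho\to0$. It is holomorphic in $s$. For $s>0$ it is the
normalization of the vector $U(\phi_{\rho,s})^*\Om$. Hence it depends only on
$\phi_{\rho,s}$ modulo composition with M\"obius maps on the left.

{\it Step 2.} Put $(x_0,x_1,x_2)=(0,1,\infty)$, with indices in $\Z/3\Z$. The
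map $g(x)=1/(1-x)$ sends $x_j$ to $x_{j+1}$. We evaluate kinks at $x_1$ on
$\partial_x$, and kinks at the other two points on the images of this vector
under $g$ and $g^2$. By (\ref{phi}),
\[
\phi_{\rho,s}(x)=x+\frac{(s-1)\rho}{1+\rho}\ \ \text{near }+\infty,\qquad
\frac1{\phi_{\rho,s}(x)}=\frac1x+\frac{(s^{-1}-1)\rho}{1+\rho}\ \
\text{near }0^+.
\]
The kinks of $\phi_{\rho,s}$ at $x_0,x_1,x_2$ are therefore
\[
\frac1{z_0}=\frac{(s^{-1}-1)\rho}{1+\rho},\qquad \frac1{z_1}=\rho,\qquad
\frac1{z_2}=\frac{(s-1)\rho}{1+\rho}.
\]
Equivalently,
\begin{equation}\label{plane}
z_0+z_1+z_2=-1,\qquad \rho=1/z_1,\qquad s=-z_0/z_2.
\end{equation}
The first relation is cyclically symmetric, and this is what we exploit.

Fix a sign $\e=\pm1$ and write $z_j=\e y_j$. On the plane $y_0+y_1+y_2=-\e$
consider the functions
\[
G_j(y)=U(g^{j-1})\,\Psi(\e/y_j,\,-y_{j-1}/y_{j+1}).
\]
Here $y_j$ is large and positive. The function $G_j$ is holomorphic in
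$y_{j+1}$ in the lower half-plane or, what is the same, in $y_{j-1}$ in the
upper half-plane, as long as the denominator in $\Psi$ does not vanish.

We claim that $G_j=G_{j+1}$ when $y_j$ and $y_{j+1}$ are both large and
positive. The two values of $s$ satisfy
\begin{equation}\label{ss}
s_j=1+\frac{y_j+\e}{y_{j+1}},\qquad
\frac1{s_{j+1}}=1+\frac{y_{j+1}+\e}{y_j},
\end{equation}
so $s_j>1>s_{j+1}$. Thus both vectors come from elements of $\G$ with kinks
$1/z_k$ at the points $x_k$ and with one more break point, between $x_j$ and
$x_{j+1}$. Once such an element is normalized on one of the other two arcs,
the three kinks determine all its M\"obius pieces. The fourth break point is
then the unique point where the two adjacent pieces are tangent. The claim
follows by Step 1.

{\it Step 3.} We restrict to the complex line
$y_j=e^{-2\pi ij/3}\zeta-\e/3$. Consider the sector
$2\pi j/3\le\arg\zeta\le2\pi(j+1)/3$. On one boundary ray $y_j$ is real, and
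on the other $y_{j+1}$ is real. Let $\Lambda$ be a large constant. For large
$R$, we use the coordinates
\[
\zeta_1=\log\frac{y_j-R}{\Lambda R-y_j},\qquad
\zeta_2=-\log\frac{y_{j+1}-R}{\Lambda R-y_{j+1}},
\]
and take $b=5\pi/6$ in Lemma \ref{tube}. On $S_0$, the numbers $y_j/R$ and
$y_{j+1}/R$ stay in a compact set disjoint from $(-\infty,0]$. By (\ref{ss}),
the relevant value of $s$ stays in a compact subset of $\C\setminus\{0\}$
independent of $R$. So $G_j$ and $G_{j+1}$ together define a function on $S_0$
as in the lemma, and its extension to $S$ tends uniformly to $\Om$ as
$R\to\infty$.

On the part of the sector where $1/2\le|\zeta|/(\sqrt\Lambda R)\le2$, we have
$\im(\zeta_1+\zeta_2)=2\pi/3+O(\Lambda^{-1/2})$. Hence this part lies in $S$,
its interior lies in the interior of $S$, and its two rays lie in $S_0$. On the
ray $\arg\zeta=2\pi j/3$, the extensions from both adjacent sectors equal $G_j$.
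By Morera's theorem the three extensions form a holomorphic function on an
annulus. The functions for different $R$ agree on the rays, so they form a
holomorphic function on a punctured neighbourhood of $\infty$, tending to $\Om$.
It is therefore equal to $\Om+O(1/|\zeta|)$.

On the ray where $y_1$ is positive, $y_0$ and $y_2$ are complex conjugates. So
$|s|=1$ there, and $s\to e^{i\pi/3}$. Taking both signs $\e$, we obtain real
numbers $w(\rho)\to1/6$ with
\begin{equation}\label{var}
\Big\|\frac{\Delta_\rho^{w(\rho)}\Om}{\lan\Om,\Delta_\rho^{w(\rho)}\Om\ran}
-\Om\Big\|=O(|\rho|),\qquad\rho\to0.
\end{equation}

{\it Step 4.} Let $\mu$ be the spectral measure of $\log\Delta_\rho$ in $\Om$.
Then $d\nu(u)=e^ud\mu(u)$ is a probability measure too. Put
$\ell(u)=\min(|u|,1)$. The denominator in (\ref{var}) is $e^{w(\rho)m}$ with
$m\le0$, by Jensen's inequality, and (\ref{var}) gives
$\|\ell(\cdot-m)\|_{L^2(\mu)}=O(|\rho|)$.

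The pair $(\om,\psi_\rho)$ is isomorphic to $(\psi_{\rho'},\om)$, where
$(1+\rho')(1+\rho)=1$. Exchanging the two states replaces $\mu$ by the
reflection of $\nu$. So we also have $\|\ell(\cdot-m')\|_{L^2(\nu)}=O(|\rho|)$
for some $m'\ge0$.

Since $\xi_\rho\to\Om$, the measure $\min(\mu,\nu)$ has mass at least $1/2$ for
small $\rho$. The triangle inequality for this measure gives $m'-m=O(|\rho|)$.
Hence both $m$ and $m'$ are $O(|\rho|)$, and
\[
\|\xi_\rho-\Om\|^2=\int(e^{u/2}-1)^2d\mu
\le\int_{u\le0}\ell^2d\mu+\int_{u>0}\ell^2d\nu=O(\rho^2).
\]

Finally, $\xi_\rho$ is the orbit of $\Om$ under the one-parameter unitary group
that implements $\beta^{-1}$ in the standard form. An orbit that is Lipschitz at
$0$ is differentiable.
\end{proof}

\subsection{Passage to diffeomorphisms}

Let $\D$ be the group of orientation preserving $C^1$ diffeomorphisms $\ga$ of
$S^1$ with $\ga'$ absolutely continuous and $\ga''$ of bounded variation. We say
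that $\ga_n\to\ga$ {\it boundedly} if $\ga_n\to\ga$ in $C^1$ and the variations
of the $\ga_n''$ are bounded. Products and inverses preserve bounded
convergence.

In M\"obius coordinates put $h=(\ga')^{-1/2}$. Then $\ga$ is M\"obius exactly
when $h$ is affine, and a kink is the jump of $h'$ divided by $h$. Given $\ga$
on $[a,b]$, let $\tilde h$ be affine on each half of this interval, equal to $h$
at $a$ and $b$, and equal to
\[
\frac{b-a}{2(\ga(b)-\ga(a))}\Big(\frac1{h(a)}+\frac1{h(b)}\Big)
\]
at the midpoint. This defines a piecewise M\"obius map with the same values and
derivatives as $\ga$ at $a$ and $b$. We call it the {\it interpolation} of these
data.

Let $v$ be the variation of $h'$ on $(a,b)$. Then $h$, and hence $\tilde h$,
differs from the chord of $h$ by $O((b-a)v)$. So the slopes of $\tilde h$ differ
from the slope of the chord by $O(v)$. Cover $S^1$ by finitely many charts and
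interpolate on finer and finer partitions. We see that each $\ga\in\D$ is a
bounded limit of elements of $\G$, with a bound on the variations that is
uniform when $\ga$ runs through a boundedly convergent sequence. If $\ga$ is the
identity on an interval, the approximations can be chosen to be so as well.

\begin{lemma}\label{states}
If $\ga_n\in\G$ and $\ga_n\to\id$ boundedly, then $\om\circ\Ad U(\ga_n)\to\om$
in norm on every $\B(I)$.
\end{lemma}

\begin{proof}
We may take $I=(a,b)$ bounded. Put $M=\B(I)$. A piecewise M\"obius
diffeomorphism $\phi$ of $I$ gives an automorphism $\th_\phi$ of $M$. Let
$\beta_{p,\kappa}$ be the automorphism given by the map that fixes $p\in I$ and
has the single kink $\kappa$ there. It is a M\"obius conjugate of $\beta_\rho$
with $\rho=\kappa(p-a)(b-p)/(b-a)$, so its action on $M_*$ is jointly continuous
in $(p,\kappa)$. By Proposition \ref{lip},
\[
\om\circ\beta_{p,\kappa}=\om+\kappa\chi_p+o(\kappa)
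\]
uniformly in $p$, where $p\mapsto\chi_p$ belongs to $C_0(I,M_*)$.

Let $h>0$ be continuous and piecewise affine on $\bar I$, with
$h''=\sum m_i\de_{p_i}$. For $0\le\la\le1$ put $h_\la=1+\la(h-1)$, and let
$\phi_\la$ be the diffeomorphism of $I$ with derivative proportional to
$h_\la^{-2}$. Its kink at $p_i$ is $\la m_i/h_\la(p_i)$, whose derivative in
$\la$ is $m_i/h_\la(p_i)^2$. Hence $\phi_{\la+\e}\phi_\la^{-1}$ is, up to a
M\"obius map, a product of maps with the single kinks
\[
\frac{\e\, m_i}{h_\la(p_i)^2\phi_\la'(p_i)}+o(\e)
\quad\text{at the points}\quad\phi_\la(p_i)+o(1).
\]
By telescoping, $\om\circ\th_{\phi_\la}$ is differentiable in norm, and we get
\[
\|\om\circ\th_{\phi_1}-\om\|\le\sup_\la\Big\|\int_I
\frac{\chi_{\phi_\la(p)}}{h_\la(p)^2\phi_\la'(p)}\,h''(dp)\Big\|.
\]

Now take $h_n=(\ga_n')^{-1/2}$. Then $\phi_1$ differs from $\ga_n|_I$ by an
affine map. The integrands tend to $\chi_p$, uniformly in $p$ and $\la$. The
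measures $h_n''$ are bounded and tend to $0$ as distributions, so
$\int\chi_p\,h_n''(dp)\to0$ in norm.
\end{proof}

\begin{lemma}\label{unit}
If $\ga_n\in\G$ and $\ga_n\to\id$ boundedly, then $U(\ga_n)\to1$ strongly for
suitable phases.
\end{lemma}

\begin{proof}
Put $\zeta_n=U(\ga_n)^*\Om$, and fix an interval $I$. By Lemma \ref{states} for
$I'$, there are unitaries $u_n\in\B(I)$ with $\zeta_n-u_n\Om\to0$. By the same
lemma for $I$, $\om\circ\Ad u_n\to\om$ in norm on $\B(I)$. Hence
\[
u_n^*\sigma_t^\om(u_n)=[D(\om\circ\Ad u_n):D\om]_t\to1
\]
strongly, so that $\Delta_I^{it}\zeta_n-\zeta_n\to0$. The dilations of intervals
generate the M\"obius group, so $U(g)\zeta_n-\zeta_n\to0$ for all M\"obius $g$.
Averaging over the rotations gives $\zeta_n-\lan\Om,\zeta_n\ran\Om\to0$. Thus
$U(\ga_n)\Om\to\Om$ for suitable phases.

If all $\ga_n$ are supported in one interval, this proves the lemma, by locality
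and the Reeh-Schlieder property. In general, fix $I$. By interpolation there are
$\tilde\ga_n\in\G$, equal to $\ga_n$ on $I$ and supported in a fixed larger
interval, with $\tilde\ga_n\to\id$ boundedly. For $Z\in\B(I)$ we get
$U(\ga_n)Z\Om=\Ad U(\tilde\ga_n)(Z)\,U(\ga_n)\Om\to Z\Om$.
\end{proof}

Let $\ga\in\D$, and choose $\ga_n\in\G$ converging boundedly to $\ga$. By Lemma
\ref{unit}, both $U(\ga_n^{-1}\ga_m)$ and $U(\ga_n\ga_m^{-1})$ tend to $1$ in the
projective unitary group. This group is Polish, hence complete for its two-sided
uniformity. So $U(\ga)=\lim U(\ga_n)$ exists, and it is independent of the
sequence. We obtain a projective representation of $\D$. By a diagonal argument
it is continuous under bounded convergence, and in particular it is continuous
on $\Diff(S^1)$.

If $\ga$ is the identity on $I$, then $U(\ga)$ commutes with $\B(I)$. For any
$\ga$ and any $K$ with $\bar K\subset I$, $\Ad U(\ga)$ maps $\B(K)$ into
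$\B(\ga I)$. By additivity, and the same statement for $\ga^{-1}$, it maps
$\B(I)$ onto $\B(\ga I)$. Thus $\B$ is conformal.

\subsection{The central charge}

Let $f$ be a profile of height $1$ in $I$. On $S^1$ its second derivative has
bounded variation, so $\hat f_n=O(|n|^{-3})$. Its mollifications $f_k$ therefore
satisfy $e^{i\de T(f_k)}\to e^{i\de T(f)}$. For the flow $\ga_t$ of $f_k$ we have
$(\log\ga_\de')'=\int_0^\de(f_k''\circ\ga_t)\ga_t'\,dt$, which shows that
$\Exp(\de f_k)\to\Exp(\de f)$ boundedly. Hence $e^{i\de T(f)}=U(\Exp\,\de f)$ up
to a phase. For $\de\ge0$, the map $\Exp(\de f)$ agrees on $I'$ with an element of
$\G$ that is the identity on the left of $I$ and the translation by $\de$ on the
right. So $\Ad e^{i\de T(f)}=\th_\de$ on $\B(I')$, by additivity.

The vector $\eta_I$ is orthogonal, for the real inner product, to $T(g)\Om$ for
all real $g$ supported in $I$. The real subspaces spanned by such vectors satisfy
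Haag duality in the M\"obius representation of lowest weight $2$, see
\cite[Section 2]{GLW}. So $i\eta_I$ is a limit of vectors $T(g)\Om$ with real $g$
supported in $I'$, and $i\eta_I\in H(\B(I'))$.

To compute the norm we may take $I=(-1,1)$, by scaling. The two-point function of
$T$ gives
\[
\|T(f)\Om\|^2=\frac{c}{48\pi^2}\int_0^\infty k\,|\widehat{f'}(k)|^2dk,\qquad
\widehat{f'}(k)=\int f'(x)e^{-ikx}dx.
\]
The infimum is attained in the closure at the semicircle density
$f'(x)=\frac2\pi\sqrt{1-x^2}$, because the operator $|d/dx|$ maps this function to
a constant on $I$. Its Fourier transform is $2J_1(k)/k$, and
$\int_0^\infty J_1(k)^2dk/k=1/2$. Hence $\|\eta_I\|^2=c/24\pi^2$. This completes
the proof of Theorem \ref{shift}.\qed

\medskip
We note two consequences. For self-adjoint $Z\in\B(I')$, the right derivative of
$\om(\th_\de Z)$ at $0$ is
\begin{equation}\label{deriv}
\frac{d}{d\de}\om(\th_\de Z)\Big|_{\de=0}=-2\,\im\lan T(f)\Om,Z\Om\ran
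=\re\lan-2i\eta_I,Z\Om\ran.
\end{equation}
By (\ref{eta}), the supremum of its square over $\|Z\Om\|\le1$ is
\begin{equation}\label{fisher}
4\|\eta_I\|^2=\frac{2c}{3\pi^2|I|^2}.
\end{equation}
This explains the constant in (\ref{defc}).

\section{Existence of shifts}
\label{exist}

We return to a two-dimensional net $\A$. If $\pi_\de$ extends to an isomorphism
$\M(O)\to\M(O_\de)$, we denote the extension by $\th_\de$. We say that $\A$ has
{\it shifts beyond $r_0$} if this happens whenever $O$ and $O_\de$ have sizes
larger than $r_0$. As $\M(O)$ is generated by two wedge algebras, the extensions
are automatically compatible with restriction, additive in $\de$, and covariant
under translations and boosts.

\begin{proposition}\label{finite}
If $c_+(r_0)<\infty$, then $\A$ has shifts beyond $r_0$. If $c_+(0)<\infty$, then
$\th_\de$ also exists for degenerate $O$. In both cases
$\|\om\circ\th_\de-\om\|\to0$ as $\de\to0$.
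\end{proposition}

\begin{proof}
In the first case, choose a double cone $O_1$ of size larger than $r_0$ with
closure in $O$. In the second case put $O_1=O$. For $\de\ge0$, $\pi_\de$ maps
$\MM(O_1)$ into itself, and
\begin{equation}\label{int}
\om(\pi_\de Z)-\om(Z)=\int_0^\de\Phi(\pi_sZ)\,ds.
\end{equation}
So on the completion of $\MM(O_1)$ in the $C^*$-norm $\sup_{s\ge0}\|\pi_sZ\|$ we
have $\|\om\circ\pi_\de-\om\|\le\de F(O_1)^{1/2}$. When this is less than $2$, the
representations $\pi_0$ and $\pi_\de$ are not disjoint. There are then non-zero
central projections $E\in\M(O_1)$ and $E'\in\M((O_1)_\de)$ such that
$ZE\mapsto\pi_\de(Z)E'$ extends to an isomorphism of the reduced algebras.

The map $Z\mapsto ZE$ is injective on $\M(O)$. In the first case this is the
Schlieder property, which follows from \cite{B2} since all small translates of $E$
commute with $\M(O)$. In the second case $E=1$, because $\M(O)'\cong\N(I)$ is a
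factor by Lemma \ref{limits}. The same holds for $E'$. So $\th_\de$ exists on
$\M(O)$ when $0\le\de F(O_1)^{1/2}<2$. Since $F((O_1)_\de)\le F(O_1)$, we may
iterate, and negative $\de$ are obtained by taking inverses.
\end{proof}

The second criterion involves no estimate. Recall that $\A$ is {\it split} if
there is a type I factor between $\A(O_1)$ and $\A(O_2)$ whenever
$\bar O_1\subset O_2$. Given $p_1<p_2<p_3$, let $O_{ij}$ be the double cone with
corners $p_i,p_j$. The associated {\it 2-interval inclusion} is
\begin{equation}\label{two}
\A(L(p_1))\vee\A(O_{23})\subset\big(\A(O_{12})\vee\A(R(p_3))\big)'.
\end{equation}
We call it {\it semifinite} if it admits a normal faithful semifinite operator
valued weight. This is the case if it has finite index, and in particular if it is
an equality.

\begin{proposition}\label{complete}
If $\A$ is split and one inclusion {\rm(\ref{two})} is semifinite, then $\A$ and
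its mirror image have shifts beyond the size $r_0$ of $O_{13}$.
\end{proposition}

\begin{proof}
For $q,q'>0$, write $q\sim q'$ if some unitary commutes with $\A(L(0))$ and acts on
$\A(R(q))$ as the translation by $q'-q$. This is an equivalence relation, and
$q\sim q'$ implies $q+v\sim q'+v$ if $v$ has non-negative coordinates.

Take $p_1=0$, and write (\ref{two}) as $N\subset N_1'$. By the split property, $N$
and $N_1$ carry faithful normal product states $\psi$ and $\psi_1$, each a product of
two restrictions of $\om$. Let ${\cal E}$ be the operator valued weight, and let
$V(t)=(d(\psi\circ{\cal E})/d\psi_1)^{it}$ be given by the spatial derivative. Then
$\Ad V(t)$ is $\sigma_t^\psi$ on $N$ and $\sigma_{-t}^{\psi_1}$ on $N_1$. So it is a
boost about $0$ on $\A(L(0))$, and the boost about $p_3$ with the same rapidity on
$\A(R(p_3))$. Composing with the inverse boost about $0$, we see that all points of
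the hyperbola $C=\{xy=r_0^2,\ x>0\}$ are equivalent.

Each point $q=(x,y)>0$ with $xy>r_0^2$ lies on a horizontal and on a vertical
translate of $C$, and both consist of points equivalent to $q$. Their slopes at $q$
are $-y^2/r_0^2$ and $-r_0^2/x^2$, which are different. Hence the equivalence classes
in this connected region are open, and there is only one.
\end{proof}

\begin{proposition}\label{IR}
If $\A$ has shifts beyond some $r_0$, then $\B_+^\IR$ has a shift and is conformal.
\end{proposition}

\begin{proof}
Given $I$ and $\de>-|I|$, the map $\th_\de$ exists on $\M(I\times J)$ for all large
$J$. It restricts to an isomorphism of $\bigcap_J\M(I\times J)$ onto
$\bigcap_J\M(I_\de\times J)$. By Lemma \ref{limits} this is a shift of $\B_+^\IR$,
and Theorem \ref{shift} applies.
\end{proof}

\section{The $c$-theorem}
\label{cthm}

Let $\Diff_c(\R)$ be the group of compactly supported diffeomorphisms of $\R$. We
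call a two-dimensional net $\A$ {\it conformal} if there is a strongly continuous
projective representation $V$ of $\Diff_c(\R)\times\Diff_c(\R)$ on $\H$ such that,
for each double cone $O$:
\begin{itemize}
\item[(C1)] $V(\ga)\A(O)V(\ga)^*=\A(\ga O)$;
\item[(C2)] if $\ga$ agrees on $O$ with a translation, possibly the identity, then
$\Ad V(\ga)$ acts on $\A(O)$ as this translation;
\item[(C3)] if $\ga$ agrees on $O$ with a pair of M\"obius maps, then
$\om\circ\Ad V(\ga)=\om$ on $\A(O)$.
\end{itemize}

\begin{theorem}\label{main}
Let $\A$ be a two-dimensional net. The functions $c_\pm$ are non-increasing, and the
following statements hold, the first two also for the index $-$.
\begin{enumerate}
\item If $c_+(r)<\infty$ for some $r$, then $\B_+^\IR$ is a conformal net with
central charge $c_+(\infty)$.
\item If $c_+(0)<\infty$, then $\B_+^\UV$ is a conformal net with central charge
$c_+(0)$. Its stress-energy tensor $T$ generates the $x$-translations of $\A$: for a
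profile $f$ of height $1$ in $(a,b)$ and $\de\ge0$, the unitary $e^{i\de\tilde T(f)}$
commutes with $\A(L(a,0))$ and induces $\tau_\de$ on $\A(R(b,0))$.
\item If $c_+(0)+c_-(0)=c_+(\infty)+c_-(\infty)<\infty$, then $\A$ is conformal.
\end{enumerate}
\end{theorem}

The next lemma turns an identity for vacuum expectation values into one for
operators.

\begin{lemma}\label{noether}
Let $T$ be the stress-energy tensor of $\B_+^\IR$ and $O=I\times J$, or let $T$ be
that of $\B_+^\UV$ and $O=I\times\{0\}$. Let $p,q$ be the corners of $O$, and let $f$
be a profile in $I$. Suppose that, for some real $\kappa$,
\begin{equation}\label{ward}
\kappa\,\Phi(Z)=-2\,\im\lan T(f)\Om,Z\Om\ran,\qquad Z=Z^*\in\MM(O).
\end{equation}
Then $\Ad e^{i\de\tilde T(f)}=\tau_{\kappa\de}$ on $\A(R(q))$ whenever
$\kappa\de\ge0$.
\end{lemma}

\begin{proof}
The operator $Q=\tilde T(f)$ is affiliated with $\A(R(p))$. The space $\A(L(p))\Om$
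contains a core of $T(f)$, by Subsection \ref{circle}. So the closures of
$(Q\pm i)\A(L(p))\Om$ contain $\Om$. Being invariant under $\A(L(p))$, they are equal
to $\H$. Thus $\A(L(p))\Om$ is a core of $Q$.

Let $X_1,X_2\in\A(L(p))$, and let $Y\in\A(R(q))$ be smooth, with derivative $\dot Y$.
The complex linear extension of (\ref{ward}), applied to $X_1^*X_2Y$, reads
\[
\kappa\lan X_1\Om,\dot YX_2\Om\ran
=i\lan QX_1\Om,YX_2\Om\ran-i\lan Y^*X_1\Om,QX_2\Om\ran.
\]
Hence $Y$ preserves the domain of $Q$, and $i[Q,Y]=\kappa\dot Y$. It follows that
$e^{-i\de Q}\tau_{\kappa\de}(Y)e^{i\de Q}$ is constant for $\kappa\de\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Monotonicity is Lemma \ref{mono}.

\medskip
1. By Propositions \ref{finite} and \ref{IR}, $\B=\B_+^\IR$ is conformal. Fix $I$. For
large $J$, the number $F(I\times J)$ is finite. So there is a unique
$v_J\in H(\M(I\times J))$ with
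\[
\Phi(Z)=\re\lan v_J,Z\Om\ran\quad(Z=Z^*\in\MM(I\times J)),\qquad
\|v_J\|^2=F(I\times J).
\]
For $J\subset J_1$, the vector $v_{J_1}$ is the real orthogonal projection of $v_J$.
As $J$ increases to $\R$, $v_J$ therefore converges to its projection $v$ onto
$\bigcap_JH(\M(I\times J))$.

This intersection is $H(\B(I'))$. Indeed, it consists of the vectors $\eta$ for which
$\lan\eta,Z\Om\ran$ is real for all self-adjoint $Z\in\A(I\times\R)$. Taking
$Z=(1-e)Xe+eX^*(1-e)$ shows that $\eta\in\H_+$, and then the condition says that
$\eta\in H(\B(I)')$.

By Kaplansky's theorem and dominated convergence, (\ref{int}) extends to
\[
\om(\th_\de Z)-\om(Z)=\int_0^\de\re\lan v_J,\th_s(Z)\Om\ran\,ds,\qquad
Z=Z^*\in\M(I\times J).
\]
For $Z$ in $\bigcap_J\M(I\times J)$, comparison with (\ref{deriv}) and (\ref{eta})
gives $v=-2i\eta_I$. By (\ref{fisher}), the number
$c_+(\infty)=\frac{3\pi^2}2|I|^2\|v\|^2$ is the central charge of $\B$.

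\medskip
2. Now let $\B=\B_+^\UV$ and $O=I\times\{0\}$, and let $E$ be the projection onto
$\K$. Then $E\in\N(I)'=\M(O)$ for all $I$, and $\B(I')=E\M(O)E$. By Proposition
\ref{finite}, $\th_\de$ exists on $\M(O)$. The projection $\th_\de(E)$ is independent
of $I$, and $E$ is boost invariant, so
\[
\om(\th_\de E)=\lim_{\la\to0}\om(\th_{\la\de}E)=1.
\]
Thus $\th_\de(E)$ fixes $\Om$ and commutes with $\N(I_\de)$, whence $\th_\de(E)\ge E$.
The same holds for $-\de$, so $\th_\de(E)=E$. Therefore $\th$ restricts to a shift of
$\B$, and $\B$ is conformal.

We have $\om(\th_\de Z)=\om(\th_\de(EZE))$, so (\ref{deriv}) holds for all
self-adjoint $Z\in\M(O)$. This gives $F(O)=4\|\eta_I\|^2$, and $c_+(0)$ is the central
charge by (\ref{fisher}). It also gives (\ref{ward}) with $\kappa=1$, so Lemma
\ref{noether} applies.

\medskip
3. Both functions are finite and constant. We use $\B=\B_+^\IR$ and the notation of
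part 1. Now $v_J$ exists for every $J$ and has the same norm as its projection $v$. So
$v_J=v$, that is,
\begin{equation}\label{const}
\Phi(Z)=-2\,\im\lan\eta_I,Z\Om\ran,\qquad Z=Z^*\in\MM(I\times J),
\end{equation}
for all $I$ and $J$. Let $f$ be a profile of height $\kappa$ in $I$, and let $s_\e$ be
the semicircle density on $(-\e,\e)$. Then
\[
\int f'(x)\,\eta_{(x-\e,x+\e)}\,dx=T(f*s_\e)\Om\to T(f)\Om\qquad(\e\to0).
\]
So (\ref{const}), applied to the small intervals $(x-\e,x+\e)\subset I$, gives
(\ref{ward}) for every $J$.

Let $\Gamma\subset\D$ be the group of smooth diffeomorphisms of $\R$ that are the
identity near $-\infty$ and a translation near $+\infty$. For $\ga\in\Gamma$, let
$V_+(\ga)$ be the operator on $\H$ corresponding to $U(\ga)$. This is a projective
representation. We claim that, for all $y$:
\begin{itemize}
\item[(a)] if $\ga$ is the identity on $(-\infty,a]$, then $V_+(\ga)\in\A(R(a,y))$;
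\item[(b)] if $\ga$ is the translation by $\de$ on $[b,\infty)$, then
$\Ad V_+(\ga)=\tau_\de$ on $\A(R(b,y))$.
\end{itemize}
Statement (a) follows from Lemma \ref{limits}. For (b) with $\de=0$, we write $\ga$ as
a product of exponentials of vector fields with compact support in $(-\infty,b+\e)$,
apply Lemma \ref{noether} with $\kappa=0$, and let $\e\to0$. The case $\de>0$ reduces
to this one by composing with the flow of a profile of height $1$ and using the lemma
with $\kappa=1$. The case $\de<0$ follows by taking inverses.

Next, $\Ad V_+(\ga)$ maps $\A(R(x,y))$ onto $\A(R(\ga x,y))$. By (b) we may assume that
$\ga x=x$. For $\e>0$, write $\ga=\ga_2\ga_1$ in $\Gamma$, with $\ga_1$ the identity on
$[x+\e,\infty)$ and $\ga_2$ the identity on $(-\infty,x]$. By (a) and (b),
$\A(R(x+\e,y))$ is mapped into $\A(R(x,y))$. Let $\e\to0$, and do the same for
$\ga^{-1}$. By duality, $\A(I\times J)$ is then mapped onto $\A(\ga I\times J)$.

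If $\ga$ is the translation by $\de$ on $I=(a,b)$, write $\ga=\ga_2\ga_1$, with $\ga_1$
the identity on $(-\infty,b]$ and $\ga_2$ the translation by $\de$ on $[a,\infty)$. We
get $\Ad V_+(\ga)=\tau_\de$ on $\A(I\times J)$. If $\ga$ is M\"obius on $I$ and
$Z\in\A(I\times J)$, then $eZe\in\B(I)$, so
\[
\om(\Ad V_+(\ga)(Z))=\om(\Ad U(\ga)(eZe))=\om(Z).
\]

Finally, if $\ga$ is supported in a bounded $I$, then $V_+(\ga)\in\A(I\times J)$ for
every $J$, by (a), (b) and duality. The mirror image gives a representation $V_-$ with
the corresponding properties. By locality, $V_+$ and $V_-$ commute on $\Diff_c(\R)$. So
$V(\ga_+,\ga_-)=V_+(\ga_+)V_-(\ga_-)$ satisfies (C1)--(C3).
\end{proof}

\section{Applications and remarks}
\label{appl}

\subsection{Scale invariance}

We say that $\A$ is covariant under the dilation by $\la>0$ if there is a unitary $D$
with $D\Om=\Om$, $D\A(O)D^*=\A(\la O)$ and $DU(p)D^*=U(\la p)$.

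\begin{theorem}\label{scale}
Let $\A$ be a split two-dimensional net with a semifinite 2-interval inclusion. Then the
nets $\B_\pm^\IR$ are conformal. If $\A$ is covariant under the dilation by one
$\la\ne1$, then $c_\pm$ are finite constants and $\A$ is conformal.
\end{theorem}

\begin{proof}
The first statement follows from Propositions \ref{complete} and \ref{IR}.

For the second, we may take $\la>1$. The product of $D$ and a boost implements
$(x,y)\mapsto(x,\la^2y)$. So $\th_\de$ exists for all double cones. Also
$c_+(\la r)=c_+(r)$, so the monotone function $c_+$ is constant. By Theorem \ref{main} it
remains to see that it is finite.

Fix $I$ and $\de>0$. For $J\ni0$, let $b_J$ be the infimum of $\|\eta-\Om\|$ over the
vectors $\eta$ that induce $\om\circ\th_\de$ on $\M(I\times J)$. It decreases as $J$
grows, and $b_{\la^2J}=b_J$. Hence it is a constant $b(\de)$.

Let $\eta$ be such a vector for one $J$. Put $\xi=e^{-i\de T(f)}\Om$, where $T$ belongs to
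$\B^\IR_+$ and $f$ is a profile of height $1$ in $I$. By Theorem \ref{shift}, $\eta$ and
$\xi$ induce the same state on $\A(I\times\R)'$. So $\xi=u\eta$ for a partial isometry
$u\in\A(I\times\R)$. By the theorems of Kaplansky and Russo-Dye, $u$ is in the weakly
closed convex hull of the unitaries of $\bigcup_J\A(I\times J)$. For each such unitary
$u_1$, the vector $u_1\eta$ is admissible for all large $J$, so
$\re\lan\Om,u_1\eta\ran\le1-b(\de)^2/2$. Hence
\[
b(\de)\le\|\xi-\Om\|\le\de\,\|T(f)\Om\|.
\]

For self-adjoint $Z\in\MM(I\times J)$ we have
\[
|\om(\pi_\de Z)-\om(Z)|\le b(\de)\big(\|Z\Om\|+\|\pi_\de(Z)\Om\|\big).
\]
Dividing by $\de$ and letting $\de\to0$, we get $F(I\times J)\le4\|T(f)\Om\|^2$.
\end{proof}

\subsection{The case $c<1$}

\begin{corollary}\label{ade}
Let $\A$ be a two-dimensional net.
\begin{enumerate}
\item The numbers $c_+(0)$ and $c_+(\infty)$ belong to
\[
\Big\{1-\frac6{m(m+1)}:m=2,3,\dots\Big\}\cup[1,\infty].
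\]
\item Suppose that $c_+(r)<1$ for one $r$, as is the case if $c_+(0)\le1$ and $c_+$ is not
constant. Then $\B_+^\IR$ is completely rational. It is one of the nets of \cite{KL}, which
are labeled by the pairs of Dynkin diagrams of types $A_n$, $D_{2n}$, $E_6$, $E_8$ with
consecutive Coxeter numbers.
\item If $c_+(r)<1/2$ for one $r$, then $\ker P_-=\C\Om$.
\item If $P_+\ne0$, then $c_+(0)\ge1/2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Statement 1 follows from Theorem \ref{main} and \cite{FQS}, and statement 2 from
\cite[Theorem 5.1]{KL}. In statement 3 we get $c_+(\infty)=0$, so $\B_+^\IR$ is trivial.
For statement 4, $c_+(0)<1/2$ gives $c_+(0)=0$. Then $\lan X^*\Om,P_+Y\Om\ran=0$ for
$X\in\A(L(p))$ and smooth $Y\in\A(R(q))$, so $P_+=0$.
\end{proof}

\subsection{Remarks}

Theorem \ref{scale} needs hypotheses of the kind we impose. A M\"obius covariant net $\B$ on
$S^1$ gives a dilation covariant net $\A(I\times J)=\B(I)$, which satisfies {\bf D} exactly
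when $\B$ is strongly additive. The infinite tensor products in \cite{CW} are strongly
additive and not diffeomorphism covariant, and they are not split. We do not know whether the
assumption on the 2-interval inclusion can be dropped.

The nets $\B_\pm^\IR$ and $\B_\pm^\UV$ describe only the chiral observables at the two ends.
We have not constructed the full two-dimensional scaling limits. Statement 3 of Corollary
\ref{ade} excludes massless waves, but we have not shown that $c_\pm(\infty)=0$ implies a mass
gap. We expect that $c_\pm(0)=1$ for the $P(\phi)_2$ models, in which case statement 2 would
apply to each of them for which $c_+$ is not constant. This value of $c_\pm(0)$ is not
proved here.

\end{document}
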